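\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spn}{span}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}

\begin{document}

\title{$C^2$ isometric embeddings below the Janet dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every $r\geq1$ and all sufficiently large $n$, every smooth Riemannian $n$-manifold has local isometric embeddings of class $C^{2,\alpha}$ into Euclidean space of dimension $n(n+1)/2-r$. The equations are overdetermined in these dimensions and in general have no smooth solutions. Thus the Janet dimension is not a lower bound for embeddings with continuous second fundamental form. The proof is a convex integration scheme that converges in $C^2$. It uses oscillations in characteristic directions, arranged in a finite chain in which each generation of waves absorbs the errors of the preceding one.
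\end{abstract}

\maketitle

\section{Introduction}

A map $u$ from a Riemannian manifold $(M^n,g)$ to $\R^N$ is \textbf{isometric} if it pulls the Euclidean metric $e$ back to $g$. In coordinates,
\begin{equation}\label{eq:iso}
 u^*e=\nabla u^T\nabla u=g .
\end{equation}
This is a system for $N$ functions, and the number of equations is the \textbf{Janet dimension}
\[
 s_n=\frac{n(n+1)}2 .
\]
For analytic metrics, local solutions exist when $N=s_n$, by the theorem of Janet and Cartan \cite{Jan,Car}. The smooth problem in this dimension is much more delicate, see \cite{BGY} and, for a recent solution when $n=4$, \cite{Long}. When $N<s_n$, a generic metric has no smooth local solutions at all \cite{GR}. At the other end of the regularity scale the number of equations is irrelevant: Nash and Kuiper \cite{Nash,Kui} found local $C^1$ solutions for $N=n+1$.

The question of how the necessary dimension depends on regularity between these extremes goes back to Gromov and Rokhlin \cite{GR}, see also \cite{PDR,Gro17}. The class $C^2$ is of particular interest, since it is the natural class for the classical geometry of submanifolds. The second fundamental form is then continuous and satisfies the Gauss equation, which excludes the Nash--Kuiper construction. On the other hand, the obstructions that force $N\geq s_n$ involve derivatives of higher order. It has therefore remained open whether $s_n$ dimensions are needed in order to realize every smooth metric locally by a $C^2$ embedding. We prove that they are not.

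\begin{theorem}\label{thm:main}
Let $\alpha=10^{-3}$. For every integer $r\geq1$ there is $n_0(r)$ with the following property. If $n\geq n_0(r)$, then every point of a smooth Riemannian $n$-manifold has a neighborhood that admits an isometric embedding of class $C^{2,\alpha}$ into $\R^{s_n-r}$.
\end{theorem}

\begin{remark}
The closest existence results obtained by convex integration concern the classes $C^{1,\theta}$, $\theta<1$. Small exponents are attained in codimension one \cite{CDS,CHI}, and larger ones in higher codimension \cite{LL}. K\"all\'en \cite{Kal} reached every $\theta<1$ in large codimension, and Cao, Hirsch, Inauen and Lewicka \cite{CHIL} did so locally for $N=s_n+1$. In these schemes the second derivatives of the approximating maps are unbounded. We know of no earlier existence theorem for arbitrary smooth metrics in the class $C^2$, or even $C^{1,1}$, with $N<s_n$.
\end{remark}

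In general our solutions cannot be smooth anywhere:

\begin{corollary}
Let $n\geq n_0(r)$. There is a real analytic metric on an $n$-ball that has a $C^{2,\alpha}$ isometric embedding into $\R^{s_n-r}$, although no nonempty open subset has a smooth isometric immersion into this space.
\end{corollary}

\begin{proof}
For large $k$ we have $(s_n-r)\binom{n+k+1}{n}<s_n\binom{n+k}{n}$. The $k$-jet of $u^*e$ is a polynomial function of the $(k+1)$-jet of $u$, so it lies in a proper algebraic subset. Choose a polynomial metric whose $k$-jet at the origin, and hence at all nearby points, is outside this subset. Now apply Theorem~\ref{thm:main}.
\end{proof}

Let us describe the proof. A small normal displacement $v$ and a tangential displacement $\psi/2$ change the induced metric, to leading order, by
\begin{equation}\label{eq:model}
 \sym\nabla\psi-2Bv+\nabla v^T\nabla v,
\end{equation}
where $B$ is the second fundamental form. Below the Janet dimension the linear part is overdetermined, so the quadratic term has to supply what is missing. But if $\nabla^2v$ is small, then $Bv$ dominates the quadratic term. We therefore let $v$ oscillate only in \emph{characteristic} directions, for which $Bv$ is a symmetric gradient to leading order. Such directions are classical in this subject \cite{BGY,BBG}.

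The error caused by modulating the amplitude of a characteristic wave is still too large for a Nash iteration. It is, however, concentrated near a few known frequencies. In high dimension we can choose further characteristic waves that tolerate modulation at exactly these frequencies, and these waves absorb the error. After a fixed number of generations the remaining error is small enough for the procedure to start again. The algebraic conditions that link the generations can be maintained under small changes of $B$, and this allows us to iterate with summable $C^2$ increments.

Several ingredients are known. The organization in stages follows \cite{Nash,CDS}, the repeated correction of amplitudes at fixed frequencies is due to K\"all\'en \cite{Kal}, and oscillatory errors are removed by tangential displacements as in \cite{CHI}. Our use of disjoint slabs is related to the disjointly supported building blocks of \cite{DS}.

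Section~\ref{sc:flat} contains notation and two facts about the Gauss equation. In Section~\ref{sc:geometry} we construct the chains of characteristic directions. Section~\ref{sc:model} treats the model operator \eqref{eq:model}, and Section~\ref{sc:exact} completes the proof of Theorem~\ref{thm:main}. Section~\ref{sc:remarks} comments on the scope of the result.

\section{Flat second fundamental forms}\label{sc:flat}

Fix $r\geq1$ and put
\[
 S=\Sym^2\R^n,\qquad m=s_n-n-r .
\]
We identify vectors and covectors, and write $\xi\odot\zeta=\frac12(\xi\otimes\zeta+\zeta\otimes\xi)$ and $\xi^2=\xi\otimes\xi$. For $B=(B_1,\dots,B_m)\in S^m$ and $\nu\in\R^m$ let $B\nu=\sum_i\nu_iB_i$, and let $W=W(B)=B\R^m\subset S$.

The notation $f=O_J(a,\lambda)$ means that $|\nabla^if|\leq Ca\lambda^{-i}$ for $0\leq i\leq J$. If $J=\infty$, the constant may depend on $i$. Constants may depend on $n$ and $r$, but never on the parameters $K$ and $\lambda$ below.

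For a tuple $B$ of elements of $S$, let $Q(B)$ be the class of $\sum_iB_i\otimes B_i$ in $\Sym^2S/\Sym^4\R^n$. This is the curvature tensor given by the Gauss equation. We call $B$ \textbf{flat} if $Q(B)=0$. Every tuple of squares $\xi^2$ is flat.

\begin{lemma}\label{lem:start}
If $B\in S^m$ is flat, there is a homogeneous cubic map $\psi_0$ such that $u_0(x)=(x+\psi_0(x),\frac12B(x,x))$ satisfies $u_0^*e=e+\nabla\psi_0^T\nabla\psi_0$.
\end{lemma}

\begin{proof}
The tensor $F=\sum_iB_i\otimes B_i$ is totally symmetric. Take $\psi_0(x)=-\frac16F(x,x,x,\cdot)$.
\end{proof}

\begin{lemma}\label{lem:block}
Fix $p$, let $n$ be large, and let $E\subset\R^n$ be a subspace of dimension $p$. There is a tuple $B'$ of squares, linearly independent modulo $E\odot\R^n$, at which $Q$ is a submersion.
\end{lemma}

\begin{proof}
By duality, $Q$ is a submersion at $B'$ if and only if every symmetric bilinear form $Z$ on $S$ with
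\[
 Z(B_i',\cdot)=0\ \text{ for all }i,\qquad Z(\xi^2,\xi^2)=0\ \text{ for all }\xi
\]
vanishes. For large $n$ there is a graph on $\{1,\dots,n\}$ with at least $pn$ edges and no $4$-cycle, since the maximal number of edges in such a graph is $(\frac12+o(1))n^{3/2}$, see \cite{ERS}. Let $B'$ consist of all $\ee_a^2$ and of $(\ee_a+\ee_b)^2$ for the non-edges $ab$. The first condition makes $Z$ a quadratic form in the matrix entries belonging to edges. Distinct unordered pairs of edges give distinct quartic monomials in $\xi$, so the second condition gives $Z=0$.

The number of squares used is at most $s_n-pn\leq\dim\Sym^2(\R^n/E)$. After a small generic perturbation of the underlying vectors they are independent modulo $E\odot\R^n$, and $Q$ is still a submersion.
\end{proof}

\section{Geometry of the characteristic directions}\label{sc:geometry}

We first fix some combinatorial data, which depend on $r$ only. There are finitely many \textbf{waves} $j=1,2,\dots$, divided in order into \textbf{generations} $\gamma=0,1,\dots,90$. Generation $\gamma$ contains $q_\gamma$ waves, where
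\[
 q_0=r+2,\qquad q_1=\dots=q_{30}=q,\qquad q_{31}=\dots=q_{90}=r+1 .
\]
The waves of generations $31,\dots,90$ are called \textbf{late}. Consider the pairs consisting of a late wave $j$ and a monomial of degree less than $312(r+1)$ in variables $z_i$ indexed by the late waves $i<j$. We call these pairs \textbf{protected}. Their number $\pi$ does not depend on $q$, so we may set
\[
 q=\pi+r+1,\qquad R=312q .
\]
The last wave of generation $0$, number $r+2$, is denoted by $*$.

Each wave will have a \textbf{direction} $\xi_j\in\R^n$. The \textbf{sources} of wave $j$ are the expressions $P=0$ and $P=\xi_a\odot\xi_b$ with $*<a\leq b<j$. For $z\in\R^{j-1}$ put
\[
 \xi_j(z)=\xi_j+\sum_{i<j}z_i\xi_i .
\]

\begin{definition}
A \textbf{chain} for $B\in S^m$ consists of directions $\xi_j$ and, for every wave $j$ and each of its sources $P$, polynomials $\zeta_{j,P}\colon\R^{j-1}\to\R^n$ and $\nu_{j,P}\colon\R^{j-1}\to\R^m$ of degree less than $R$, such that
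\begin{equation}\label{eq:chain}
 B\nu_{j,P}(z)=P+\xi_j(z)\odot\zeta_{j,P}(z)+O(|z|^R),
\end{equation}
and such that the coefficients of all the $\nu_{j,P}$ together form an orthonormal family. The coefficients of the $\nu_{j,0}$ that belong to protected pairs are the \textbf{protected normals}. We write $W^\flat\subset W$ for the image under $B$ of their orthogonal complement.
\end{definition}

For $P=0$, \eqref{eq:chain} says that $\xi_j$ is characteristic and stays so, to high order, when it is tilted towards earlier directions. The other sources will serve to remove the interaction of a wave with itself.

\begin{proposition}\label{prop:geometry}
Let $n$ be sufficiently large. There are a flat $B_0\in S^m$, a finite set $\Sigma$, and for each $\sigma\in\Sigma$ a chain depending smoothly on $B$ near $B_0$, such that the following hold. Here $\eta_\sigma$ denotes the direction $\xi_*$ of the chain $\sigma$.
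\begin{itemize}
\item[(i)] The chains coincide, except for $\xi_*$, the polynomials of wave $*$, and the coefficients of monomials divisible by $z_*$.
\item[(ii)] We have $\xi_1^2+\dots+\xi_{r+1}^2\in W$ and $\sum_\sigma\eta_\sigma^2\in W$, and the $\eta_\sigma^2$ span $S/W$.
\item[(iii)] $S=W\oplus(\ee_1\odot\R^n)\oplus\spn\{\xi_1^2,\dots,\xi_r^2\}$.
\item[(iv)] In each chain, for every wave $j$ of generation $\gamma<90$,
\[
 S=W+\xi_j\odot\R^n+\spn\{\xi_i^2: i\text{ of generation }\gamma+1\}.
\]
If $\gamma<30$, this holds with $W^\flat$ in place of $W$.
\end{itemize}
\end{proposition}

\begin{proof}
\step{Step 1: The equations.}
Comparing coefficients in \eqref{eq:chain} gives one equation for each $T=(j,P,\kappa)$, where $\kappa$ is a multi-index with $|\kappa|<R$:
\begin{equation}\label{eq:coeff}
 B\nu_T=\Phi_T:=\mathbf 1_{\{\kappa=0\}}P+\xi_j\odot\zeta_T+\sum_{i:\,\kappa_i>0}\xi_i\odot\zeta_{(j,P,\kappa-1_i)} .
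\end{equation}
Call $T$ special if $j=*$ or $\kappa_*>0$. We form two groups of equations.

The first group consists of the non-special equations \eqref{eq:coeff}, the \emph{extra} equation $B\nu=\xi_1^2+\dots+\xi_{r+1}^2$ with a new unknown $\nu$, and the orthonormality of its normals. Its unknowns are these normals, the $\zeta_T$ for non-special $T$, and the $\xi_j$ for $j\neq*$.

The second group consists of two copies of the special equations, each with its own unknowns $\nu_T,\zeta_T,\xi_*$. The two copies of $\xi_*$ are called $\eta$ and $\eta'$. We add the extra equation $B\nu'=\eta^2+\eta'^2-\tau$, where $\tau\in S$ is a parameter. We also require the normals of this group to be orthonormal and orthogonal to those of the first group.

Let $\tau=0$ for now. From here on $T$ runs over the tensor equations of both groups, including the extra ones. Let $t$ be their number and $\Phi_T$ their right-hand sides. Assign to the unknown directions and to the $\zeta_T$ distinct standard basis vectors other than $\ee_1$. Let $E$ be the span of these vectors and $\ee_1$. Then $t$ and $p=\dim E$ depend on $r$ only. We will repeatedly use the following observation:
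\begin{equation}\label{eq:private}
 \parbox{0.84\textwidth}{each product of a direction with a $\zeta_T$, and the square of each direction of generation $0$, occurs in at most one right-hand side.}
\end{equation}
In particular the $\Phi_T\in\Sym^2E$ are linearly independent.

Consider the affine space of linear maps $\beta\colon E\odot\R^n\to\R^{n+r}\times\R^t$ that send the $\Phi_T$ to the standard basis of $\{0\}\times\R^t$. A generic $\beta$ is surjective. We establish two more generic properties.

\step{Step 2: Transversality.}
Fix one of the groups, and in this step let $T$ run over its tensor equations only. For a covector unknown $y$ of the group, the derivative of $\Phi_T$ with respect to $y$ has the form $w\mapsto\partial_y\Phi_T\odot w$ with $\partial_y\Phi_T\in E$. We claim that, for generic $\beta$, the only linear functionals $f_T$ on $\R^{n+r+t}$ with
\begin{equation}\label{eq:conormal}
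 \sum_Tf_T\bigl(\beta(\partial_y\Phi_T\odot w)\bigr)=0\qquad\text{for all such $y$ and all }w\in E^\perp
\end{equation}
are $f_T=0$.

Suppose that the $f_T$ span a space $F$ of dimension $\rho\geq1$, and put
\[
 X_y=\sum_T\partial_y\Phi_T\otimes f_T\in E\otimes F .
\]
We first show that
\begin{equation}\label{eq:rank}
 \dim\spn\{X_y\}\geq\rho+1 .
\end{equation}
Let $F_0\subset F$ be spanned by the $f_T$ other than the extra one. For $T$ belonging to wave $j$, the tensor $X_{\zeta_T}$ equals $\xi_j\otimes f_T$ plus terms whose first factor is an earlier direction. Choose indices $T$ for which the $f_T$ form a basis of $F_0$. The corresponding $X_{\zeta_T}$ are independent, as one sees by looking at the latest direction in a linear relation. They lie in $E\otimes F_0$, and their first factors involve only directions.

If $F_0\neq F$, then $\dim F_0=\rho-1$. Two different directions $y$ from the extra equation give two tensors $X_y$ that are independent modulo $E\otimes F_0$, and \eqref{eq:rank} follows. If $F_0=F$, choose a non-extra $T$ with $f_T\neq0$. Then $\Phi_T$ contains a term $y\odot\zeta$, where $y$ is one of the unknown directions of the group. (In the second group this is true because $T$ is special.) By \eqref{eq:private}, $X_y$ has the nonzero component $\zeta\otimes f_T$, and \eqref{eq:rank} follows again.

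The restriction of $\beta$ to $E\odot E^\perp\cong E\otimes E^\perp$ is arbitrary. Hence, for a fixed tuple $(f_T)$ of rank $\rho$, \eqref{eq:conormal} imposes at least $(\rho+1)(n-p)$ independent linear conditions on $\beta$. The tuples of rank $\rho$ form a manifold of dimension at most $\rho(n+r+2t)$. For large $n$,
\[
 \rho(n+r+2t)<(\rho+1)(n-p)\qquad\text{for all }1\leq\rho\leq t .
\]
So the maps $\beta$ that admit a nonzero solution form a null set, as claimed.

\step{Step 3: Spanning.}
Let $j$ be a wave of generation $\gamma<90$, where for $j=*$ we take either copy. The space
\[
 L=\xi_j\odot\R^n+\spn\{\xi_i^2:i\text{ of generation }\gamma+1\}
\]
has dimension $n+q_{\gamma+1}$. By \eqref{eq:private}, a combination of the $\Phi_T$ that lies in $L$ involves only the indices $T=(j,P,0)$. The nonzero sources of wave $j$ are independent modulo $L$. Hence $L\cap\spn\{\Phi_T\}$ is the line spanned by $\Phi_{(j,0,0)}$, and $\beta$ is unconstrained on a complement of this line in $L$.

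This complement has dimension $n+r+\pi$ if $\gamma<30$, and $n+r$ otherwise. Thus, for generic $\beta$, the space $\beta(L)$ projects onto $\R^{n+r}$. If $\gamma<30$, it projects onto $\R^{n+r}\times\R^\pi$, where $\R^\pi\subset\R^t$ corresponds to the protected pairs. In the same way, $\ee_1\odot\R^n+\spn\{\xi_1^2,\dots,\xi_r^2\}$ meets $\spn\{\Phi_T\}$ trivially, so for generic $\beta$ its image projects isomorphically onto $\R^{n+r}$.

\step{Step 4: The choice of $B_0$.}
Fix a surjective $\beta$ with the properties from Steps 2 and 3. They are open conditions. Take $B'$ from Lemma~\ref{lem:block}, extend $\beta$ to $S$ so that it vanishes on the entries of $B'$, and complete $B'$ by a tuple $B''$ to a basis of $\ker\beta$. The tuple
\[
 \bigl(B',\ \varepsilon B'',\ (\varepsilon\Phi_T)_T\bigr)
\]
has $m$ entries, and its image under $Q$ is $O(\varepsilon^2)$. As $Q$ is a submersion at $B'$, a change of $B'$ by $O(\varepsilon^2)$ makes this tuple flat. Call the result $B_0$.

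We adjust $\beta$ by $O(\varepsilon^2)$, keeping its values on the $\Phi_T$, so that its kernel is again spanned by the first two blocks of $B_0$. For small $\varepsilon>0$ the open conditions survive. Multiply all covector unknowns by $\sqrt\varepsilon$ and let the $\nu_T$ be the last $t$ coordinate vectors of $\R^m$. This solves both groups at $(B,\tau)=(B_0,0)$. Moreover $W=\beta^{-1}(\{0\}\times\R^t)$, and $W^\flat$ is the subspace on which the protected coordinates of $\beta$ also vanish. So Step 3 gives (iii) and (iv) at this solution.

Each group is a submersion with respect to its own unknowns. Indeed, consider a functional annihilating the range of its linearization, with components $h_T\in S^*$ for the tensor equations. Varying $\nu_T$ orthogonally to all the normals shows that $h_T$ vanishes on $\ker\beta$, so that $h_T=f_T\circ\beta$. Varying the covectors gives \eqref{eq:conormal}, whence $h_T=0$. The remaining components vanish as well, because the orthonormality relations are independent.

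By the implicit function theorem we can solve the first group smoothly for $B$ near $B_0$, and then the second group for $(B,\tau)$ near $(B_0,0)$. Let $\tau$ run through a finite set of small tensors that spans $S$ and has sum zero. Each value of $\tau$ gives two chains, one for each copy, with $\eta^2+\eta'^2-\tau\in W$. Let $\Sigma$ index all these chains. Then (i) and (ii) hold by construction, and (iii) and (iv) by continuity.
\end{proof}

From now on we fix $n$, these chains, and a compact neighborhood $\mathcal U$ of $B_0$ near which the conclusions of Proposition~\ref{prop:geometry} hold.

\section{Approximate solutions of the quadratic model}\label{sc:model}

In this section $K$ is a large parameter and
\[
 \delta=K^{-156}.
\]
We solve the model equation with slowly varying data, up to a very small error.

\begin{proposition}\label{prop:model}
Let $\Omega\subset\R^n$ be a ball. Let $B$ and $D$ be smooth maps from the $K$-neighborhood of $\Omega$ to $\mathcal U$ and to $S$, respectively, with
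\[
 \nabla B=O_\infty(\delta/K,K),\qquad D=O_\infty(K^{-231},K).
\]
If $K$ is large, there are smooth maps $v\colon\Omega\to\R^m$ and $\psi\colon\Omega\to\R^n$ such that
\begin{itemize}
\item[(i)] $\sym\nabla\psi-2Bv+\nabla v^T\nabla v=D+O_\infty(K^{-594},\delta)$,
\item[(ii)] $v,\nabla v,\psi,\nabla\psi=O_\infty(1,\delta)$,
\item[(iii)] $\nabla^2v=O_\infty(K^{-49},\delta)$ and $\nabla^3v=O_\infty(K^{17},\delta)$.
\end{itemize}
The constants do not depend on $\Omega$.
\end{proposition}

\begin{proof}
We evaluate the chains at $B(x)$. Their directions and coefficients then become functions of $x$, with gradients $O_\infty(\delta/K,K)$.

\step{Step 1: Frequencies and packets.}
If $j$ is the $i$-th wave of generation $\gamma$, put
\[
 \mu_j=\begin{cases}K^{60+i/(2q_0)}&\text{if }\gamma=0,\\ K^{65+\gamma+i/(2q_\gamma)}&\text{if }\gamma\geq1,\end{cases}
 \qquad\qquad \theta_\gamma=K^{-115-2\gamma}.
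\]
We also use $\theta_{91}=K^{-297}$. Since $K^{60+\gamma}\leq\mu_j\leq K^{66+\gamma}\leq\delta^{-1}$, we have
\begin{equation}\label{eq:param}
 \theta_\gamma\mu_j\leq K^{-49},\qquad \theta_\gamma\mu_j^2\leq K^{17},\qquad
 \theta_\gamma\mu_j^{-2}\leq K^{-1}\theta_{\gamma+1}^2=K^{-5}\theta_\gamma^2 .
\end{equation}

Cover $\Omega$ by balls $U$ of radius $K/4$ and bounded overlap, with centers $x_U$. Choose functions $\chi_U=O_\infty(1,K)$ supported in $U$, with $\sum\chi_U^2=1$ on $\Omega$. Give each ball a number $c_U$ from a fixed finite subset of $[1,2]$ that is linearly independent over $\mathbb Q$, in such a way that intersecting balls receive different numbers. Finally, fix smooth $1$-periodic functions $b_\sigma$, $\sigma\in\Sigma$, with disjoint supports and $\int_0^1b_\sigma^2=1$. The chain $\sigma$ will be used in the slabs $\{x_1\in\operatorname{supp}b_\sigma\}$. Define the constant covectors
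\[
 k_{U,j}=c_U\mu_j\xi_j(x_U).
\]
For $j=*$ there is one such covector for each $\sigma$.

A \textbf{packet of size $a$} is an expression
\[
 A(x,x_1)\,\ee^{\ii k\cdot x},\qquad k=\sum_{U,j}l_{U,j}k_{U,j},
\]
where the $l_{U,j}$ are bounded integers, $A(x,y)$ is $1$-periodic in $y$, and
\[
 |\nabla_x^i\partial_y^{i'}A|\leq C_{i,i'}\,aK^{-i}.
\]
We require $A$ to vanish outside every ball $U$ that occurs in $k$. If wave $*$ occurs in $k$, then only one $\sigma$ may occur, and $A$ must vanish for $y\notin\operatorname{supp}b_\sigma$. The \textbf{level} of the packet is the largest $j$ for which some $l_{U,j}\neq0$. If there is none, the level is $0$, and we assign it to generation $-1$.

All expressions below are sums of packets, with a bounded number of terms near each point, and $O(a)$ denotes such a sum of size $a$. Products of packets are packets. Real functions are represented by conjugate pairs, and all our operations respect conjugation. We perform a bounded number of operations, so the bounds implicit in these definitions are independent of $K$.

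For a packet of level $j\geq1$ the number $c=\sum_Ul_{U,j}c_U$ is bounded away from zero. On the support of the packet,
\begin{equation}\label{eq:freq}
 \frac{k}{c\mu_j}=\xi_j(z)+O(\delta),\qquad z_i=\frac{\mu_i}{c\mu_j}\sum_Ul_{U,i}c_U=O(\mu_i/\mu_j).
\end{equation}
In particular $|z|^R=O(\delta)$. When we evaluate a polynomial of the chain at this $z$, we use the index $\sigma$ that occurs in $k$. If there is none, then $z_*=0$ and the choice is irrelevant by Proposition~\ref{prop:geometry}(i).

Write $F\equiv F'$ if $F-F'=\sym\nabla\psi$ with $\psi,\nabla\psi=O(1)$. Let $Z\ee^{\ii k\cdot x}$ be an $\R^n$-valued packet of level $j\geq1$ and size $a\leq1$. Taking $\psi=Z\ee^{\ii k\cdot x}/(\ii c\mu_j)$ and using \eqref{eq:freq}, we find
\begin{equation}\label{eq:gauge}
 \xi_j(z)\odot Z\,\ee^{\ii k\cdot x}\equiv O(a/\mu_j),
\end{equation}
with an error of the same level.

A sum of packets is called \textbf{$\varepsilon$-small} if, for each $\gamma\geq-1$, its terms with level in generation $\gamma$ have size $\varepsilon\theta_{\gamma+1}^2$. Note that lower levels are allowed larger sizes. Our aim is to make the residual
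\[
 \mathcal R(v)=D+2Bv-\nabla v^T\nabla v
\]
equivalent to $O(\theta_{91}^2)$.

\step{Step 2: Building blocks and their interactions.}
The map $v$ will be a sum of packets of three types. In each case $j$ is the level, $\gamma$ is its generation, and $\varepsilon\leq1$ is called the \textbf{weight}.
\begin{itemize}
\item[(a)] $A\,\nu_{j,0}(z)\ee^{\ii k\cdot x}$ with $j\geq1$ and $A$ scalar of size $\varepsilon\theta_\gamma/\mu_j$.
\item[(b)] $A\,\nu_{j,P}(z)\ee^{\ii k\cdot x}$ with $P\neq0$ and $A$ scalar of size $\varepsilon\theta_\gamma^2$.
\item[(c)] $\R^m$-valued packets of size $\varepsilon\theta_{\gamma+1}^2$, of any level $j\geq0$. If $0\leq\gamma<30$, they must be pointwise orthogonal to the protected normals.
\end{itemize}
By \eqref{eq:param}, the second derivatives of a block of weight $\varepsilon$ are $O(\varepsilon K^{-49})$, and its third derivatives are $O(\varepsilon K^{17})$. For a block $w$ of type (a), \eqref{eq:chain} and \eqref{eq:gauge} give
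\begin{equation}\label{eq:linear}
 Bw\equiv O(\varepsilon\theta_\gamma\mu_j^{-2}),\qquad\text{which is $K^{-1}\varepsilon$-small.}
\end{equation}

\smallskip
\noindent\emph{Claim.} Let $w,w'$ be blocks of weights $\varepsilon,\varepsilon'$. Unless both are of type (a) and have the same level, $\sym(\nabla w^T\nabla w')$ is equivalent to a $K^{-1}\varepsilon\varepsilon'$-small sum.
\smallskip

If both blocks have level $j\geq1$, the product has level at most $j$ and size $\varepsilon\varepsilon'\theta_\gamma^3\mu_j\leq\varepsilon\varepsilon'K^{-45}\theta_{\gamma+1}^2$. If both have level $0$, it has size $\varepsilon\varepsilon'\theta_0^4$. So assume that the level $j$ of $w'$, in generation $\gamma$, exceeds the level of $w$. Then
\begin{equation}\label{eq:parts}
 \sym(\nabla w^T\nabla w')=\sym\nabla(\nabla w^Tw')-\langle\nabla^2w,w'\rangle\equiv-\langle\nabla^2w,w'\rangle,
\end{equation}
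and the right-hand side has level $j$. If $w'$ is of type (b) or (c), its size is $\varepsilon\varepsilon'K^{-49}\theta_\gamma^2$, which suffices. If $w'$ is of type (a), then by \eqref{eq:param} it is enough to prove
\begin{equation}\label{eq:mismatch}
 \langle\nabla^2w,\nu_{j,0}(z)\rangle=O(\varepsilon/\mu_j).
\end{equation}
We may assume that the two blocks do not involve different indices $\sigma$, since otherwise their supports are disjoint. If $\nu$ is a coefficient of the chain and $\langle w,\nu\rangle$ vanishes identically, differentiating twice shows that $\langle\nabla^2w,\nu\rangle=O(\varepsilon\delta)$. By orthonormality, this proves \eqref{eq:mismatch} for $w$ of type (a) or (b).

Let $w$ be of type (c), with level in generation $\gamma'$. If $\gamma'=-1$, then $\nabla^2w=O(\varepsilon K^{-230})$. Otherwise $\nabla^2w=O(\varepsilon K^{-102-2\gamma'})$. This settles the cases $\gamma'=-1$ and $\gamma'\geq30$, in which $\nabla^2w=O(\varepsilon\delta)$. In the remaining cases $w$ is orthogonal to the protected normals, and we use that
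\[
 \nu_{j,0}(z)=(\text{a bounded combination of protected normals})+O(K^{96}/\mu_j).
\]
If $j$ is not late, this is trivial, as $\mu_j\leq K^{96}$. If $j$ is late, an unprotected monomial either contains a variable $z_i=O(K^{96}/\mu_j)$ with $i$ not late, or has degree at least $312(r+1)$ in variables of size $K^{-1/(2r+2)}$ and is therefore $O(\delta)$. Since $K^{-102}K^{96}\leq1$, we obtain \eqref{eq:mismatch}, and the claim is proved.

\step{Step 3: The interaction of a wave with itself.}
Let $j$ be a wave of generation $\gamma$. Let $A$ be a real scalar sum of packets of size $\varepsilon\theta_\gamma$, with levels in generations before $\gamma$. Expand
\[
 \sum_U\frac{\sqrt2\,\chi_UA}{c_U\mu_j}\cos(k_{U,j}\cdot x)
\]
into packets and multiply each of them by its own vector $\nu_{j,0}(z)$. The result $V_j[A]$ is linear in $A$, and it is a sum of blocks of type (a) and weight $\varepsilon$. For $j=*$ we have one such operator for each $\sigma$, applied only to multiples of $b_\sigma(x_1)$. Sums over $j$ are understood to include all $\sigma$.

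Let $A'$ be a second amplitude, of size $\varepsilon'\theta_\gamma$. We show that
\begin{equation}\label{eq:self}
 \sym\bigl(\nabla V_j[A]^T\nabla V_j[A']\bigr)\equiv AA'\xi_j^2+Bw+\bigl(K^{-1/2}\varepsilon\varepsilon'\text{-small}\bigr),
\end{equation}
where $w$ is a sum of blocks of type (b) and weight $\varepsilon\varepsilon'$.

First consider the products in which the frequencies $\pm k_{U,j}$ cancel. Their levels lie in earlier generations, where $1$-small terms may have size $\theta_\gamma^2$. Each factor has $z=O(K^{-1/2})$. Since $|\nu_{j,0}(0)|=1$ and $\sum\chi_U^2=1$, these products add up to $AA'\xi_j^2+O(K^{-1/2}\varepsilon\varepsilon'\theta_\gamma^2)$, as required.

Every other product has level $j$. Up to $O(\varepsilon\varepsilon'\theta_\gamma^2/\mu_j)$, it is a scalar packet of size $\varepsilon\varepsilon'\theta_\gamma^2$ and frequency $k+k'$, multiplied by $\mu_j^{-2}\,k\odot k'$. Let $z$ belong to $k+k'$. By \eqref{eq:freq},
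\[
 \frac k{\mu_j}=c\,\xi_j(z)+y+O(\delta),\qquad \frac{k'}{\mu_j}=c'\xi_j(z)-y+O(\delta),\qquad y=\sum_{i<j}y_i\xi_i,
\]
with $y_i=O(\mu_i/\mu_j)$, and $y=0$ if $\gamma=0$. Thus
\[
 \mu_j^{-2}\,k\odot k'=\xi_j(z)\odot Z-y^2+O(\delta)
\]
for a bounded $Z$. The terms of $y^2$ that contain a direction of generation $0$ are $O(K^{-5})$. The other terms are bounded multiples of nonzero sources $P$ of wave $j$, and
\[
 P=B\nu_{j,P}(z)-\xi_j(z)\odot\zeta_{j,P}(z)+O(\delta).
\]
By \eqref{eq:gauge}, the product is therefore equivalent to $Bw+O(K^{-5}\varepsilon\varepsilon'\theta_\gamma^2)$ with $w$ as stated. In view of \eqref{eq:param}, this proves \eqref{eq:self}.

\step{Step 4: Decomposition of errors.}
Consider an $S$-valued packet of size $\varepsilon\theta_{\gamma+1}^2$ whose level $j\geq1$ lies in generation $\gamma<90$. For large $K$, Proposition~\ref{prop:geometry}(iv) holds with $\xi_j(z)$ in place of $\xi_j$. Using a right inverse that depends smoothly on $(B,z)$, and then \eqref{eq:gauge}, we see that the packet is equivalent to
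\begin{equation}\label{eq:dec1}
 Bw+\sum_{i\text{ of generation }\gamma+1}F_i\,\xi_i^2+O(\varepsilon\theta_{\gamma+1}^2/\mu_j).
\end{equation}
Here all terms have level $j$, the $F_i$ have size $\varepsilon\theta_{\gamma+1}^2$, and $w$ is a block of type (c) and weight $\varepsilon$. For $\gamma<30$ we have used $W^\flat$.

Next let $H(x,y)$ be an $S$-valued packet of level $0$ and size $\varepsilon\theta_0^2$. By Proposition~\ref{prop:geometry}(ii) there are functions $f_\sigma(x)$ of the same size such that the $y$-mean of $H-\sum f_\sigma b_\sigma^2\eta_\sigma^2$ lies in $W$. If the mean of $H$ already lies in $W$, we take $f_\sigma=0$. Split this difference according to Proposition~\ref{prop:geometry}(iii). Its component $\ee_1\odot Z(x,y)$ has mean zero, so $Z=\partial_y\Psi$ with $\Psi$ periodic, and
\[
 \ee_1\odot Z(x,x_1)=\sym\nabla\bigl[\Psi(x,x_1)\bigr]+O(\varepsilon\theta_0^2/K).
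\]
Hence
\begin{equation}\label{eq:dec0}
 H\equiv Bw+\sum_{i\leq r}F_i\,\xi_i^2+\sum_\sigma f_\sigma b_\sigma^2\eta_\sigma^2+O(\varepsilon\theta_0^2/K),
\end{equation}
where all terms have level $0$, and $w$, $F_i$ and $f_\sigma$ have size $\varepsilon\theta_0^2$.

\step{Step 5: The first approximation.}
Apply \eqref{eq:dec0} to $H=\theta_0^2\sum b_\sigma^2\eta_\sigma^2$, whose mean lies in $W$. With the resulting $F_i$ and a large constant $C_0$, define amplitudes of level $0$ by
\[
 a_i=(C_0\theta_0^2-F_i)^{1/2}\quad(i\leq r),\qquad a_{r+1}=C_0^{1/2}\theta_0,\qquad a_{*,\sigma}=\theta_0b_\sigma,
\]
and put $a_j=\theta_\gamma$ for waves of generation $\gamma\geq1$. Since $\xi_1^2+\dots+\xi_{r+1}^2\in W$ and $\theta_1^2=K^{-4}\theta_0^2$, we have
\[
 \sum_ja_j^2\xi_j^2\equiv Bw_0+O(\theta_0^2/K),
\]
where $w_0$ is of type (c) and weight $1$, and the error has level $0$. Let $w_1$ be the sum of the terms $w$ in \eqref{eq:self} for $A=A'=a_j$, and set
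\[
 v=\sum_jV_j[a_j]+\tfrac12(w_0+w_1).
\]
The tensor $D$ has level $0$ and is $K^{-1}$-small. By \eqref{eq:linear}, the claim in Step 2 and \eqref{eq:self}, the residual $\mathcal R(v)$ is equivalent to a $K^{-1/2}$-small sum.

\step{Step 6: Improvement.}
Suppose that
\[
 v=\sum_jV_j[a_j+A_j]+w,\qquad \mathcal R(v)\equiv H+O(\theta_{91}^2).
\]
Here $A_j=O(K^{-1/2}\theta_\gamma)$ for $j$ of generation $\gamma$, the map $w$ is a sum of blocks of types (b) and (c) of weight $1$, and $H$ is $\varepsilon$-small with $\varepsilon\leq K^{-1/2}$. The terms of $H$ with level in generation $90$ can be included in $O(\theta_{91}^2)$. For the others, \eqref{eq:dec1} and \eqref{eq:dec0} give
\[
 H\equiv Bw'+\sum_jF_j\xi_j^2+\bigl(K^{-1}\varepsilon\text{-small}\bigr).
\]
The map $w'$ consists of blocks of type (c) and weight $\varepsilon$. For $j$ of generation $\gamma$, the function $F_j$ has size $\varepsilon\theta_\gamma^2$ and levels in earlier generations, and $F_{*,\sigma}=f_\sigma b_\sigma^2$. Put
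\[
 A_j'=\frac{F_j}{2a_j}\quad(j\neq*),\qquad A'_{*,\sigma}=\frac{f_\sigma b_\sigma}{2\theta_0}.
\]
These are admissible amplitudes of size $\varepsilon\theta_\gamma$. By \eqref{eq:self}, adding $A_j'$ to the amplitudes increases the sum of the self-interactions by a term equivalent to
\[
 \sum_j\bigl(2a_j+2A_j+A_j'\bigr)A_j'\,\xi_j^2+Bw''+\bigl(K^{-1/2}\varepsilon\text{-small}\bigr),
\]
where $w''$ is of type (b) and weight $\varepsilon$. The first sum equals $\sum F_j\xi_j^2$ up to a $K^{-1/2}\varepsilon$-small error. Define
\[
 \tilde v=v+\sum_jV_j[A_j']+\tfrac12(w''-w').
\]
The linear terms $BV_j[A'_j]$ are controlled by \eqref{eq:linear}. Every other new quadratic term contains a factor of weight $\varepsilon$ and is covered by the claim in Step 2. Therefore
\[
 \mathcal R(\tilde v)\equiv\bigl(K^{-1/2}\varepsilon\text{-small}\bigr)+O(\theta_{91}^2),
\]
and $\tilde v$ has the same form as $v$.

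Since $\theta_{91}^2/\theta_0^2=K^{-364}$, a fixed number of repetitions gives $\mathcal R(v)\equiv O(K^{-594})$. All frequencies are $O(\delta^{-1})$, so a sum of packets of size $a$ is $O_\infty(a,\delta)$. This proves (i). The bounds (ii) and (iii) follow from the definition of $\equiv$ and from the sizes of the blocks.
\end{proof}

\section{Exact solutions}\label{sc:exact}

We now return to \eqref{eq:iso}, with target $\R^n\times\R^m=\R^{s_n-r}$. Put $J=600$, and let $g$ be a smooth metric on a ball in $\R^n$. A smooth map $u$ on this ball is called \textbf{$(K,\lambda)$-approximate} if $\lambda\leq K^{-600}$ and
\begin{align*}
 |\nabla^i(g-u^*e)|&\leq K^{-240}\lambda^{2-i}&&\text{for }0\leq i\leq J,\\
 |\nabla^{2+i}u|&\leq K^{-156}\lambda^{-i}&&\text{for }1\leq i\leq J .
\end{align*}
Let $\mathbf j_0=(\nabla u_0(0),\nabla^2u_0(0))$, where $u_0$ is the map from Lemma~\ref{lem:start} for $B_0$.

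\begin{proposition}\label{prop:stage}
There are constants $c_0,C,K_*>0$ with the following property. Let $K\geq K_*$, and let $u$ be $(K,\lambda)$-approximate on a ball of radius $\rho>\lambda$, with $|(\nabla u,\nabla^2u)-\mathbf j_0|\leq c_0$. Then on the concentric ball of radius $\rho-\lambda$ there is a map $u'$ such that
\begin{itemize}
\item[(i)] $u'$ is $(K',\lambda')$-approximate, where $K'=K^{201/200}$ and $\lambda'=K^{-178}\lambda$,
\item[(ii)] $\|u'-u\|_{C^2}\leq CK^{-49}$ and $\|u'-u\|_{C^3}\leq CK^{19}/\lambda$.
\end{itemize}
\end{proposition}

We first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose coordinates centered at the given point, with $g(0)=e$. It suffices to embed the metric with coefficients $g(\varepsilon x)$ for some $\varepsilon>0$. Indeed, if $u$ is isometric for that metric, then $\varepsilon u(x/\varepsilon)$ is isometric for $g$.

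Let $K_0$ be large and $\lambda_0=K_0^{-600}$. The tensor $e-u_0^*e$ is a homogeneous quartic polynomial, and $\nabla^3u_0$ is constant. Hence on the ball of radius $3\lambda_0$ the map $u_0$ is $(K_0,\lambda_0)$-approximate for $e$, with strict inequalities, and $|(\nabla u_0,\nabla^2u_0)-\mathbf j_0|\leq c_0/2$. For small $\varepsilon$ it is also $(K_0,\lambda_0)$-approximate for $g(\varepsilon x)$.

Iterating Proposition~\ref{prop:stage}, we obtain maps $u_k$ and parameters $K_k,\lambda_k$. The iteration can be continued indefinitely, because for large $K_0$
\[
 \sum_k\lambda_k\leq2\lambda_0,\qquad \sum_kCK_k^{-49}\leq c_0/2 .
\]
We have $\prod_{i<k}K_i=(K_k/K_0)^{200}$, and so $\lambda_k\geq\lambda_0K_k^{-35600}$. Interpolation on the ball of radius $\lambda_0$ gives
\[
 \|u_{k+1}-u_k\|_{C^{2,\alpha}}\leq C(\lambda_0)\,K_k^{-49(1-\alpha)+35619\alpha}.
\]
For $\alpha=10^{-3}$ the exponent is negative. Thus $u_k$ converges in $C^{2,\alpha}$. The limit is isometric, since $|g(\varepsilon\,\cdot)-u_k^*e|\leq\lambda_k^2$. Being an immersion, it is an embedding near the origin.
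\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stage}]
Put $D=g-u^*e$, $\ell=\lambda/K$ and $h=\lambda/K^2$. Let $\bar u$ and $\bar D$ be the convolutions of $u$ and $D$ at scale $\ell$ with a fixed kernel, supported in the unit ball, whose moments of orders $1,\dots,J+1$ vanish. Taylor's formula gives
\begin{equation}\label{eq:moll}
 D-\bar D=O_J(\lambda^2K^{-J},\ell),\qquad \nabla(u-\bar u)=O_J(\lambda K^{-J},\ell).
\end{equation}
Moreover $\bar D=O_\infty(K^{-240}\lambda^2,\ell)$ and $\nabla^3\bar u=O_\infty(\delta/\lambda,\ell)$.

Let $\mathbf n(x)$ be an isometry from $\R^m$ onto the normal space of $\bar u$. We choose it as a smooth function of $\nabla\bar u(x)$ that equals the standard inclusion at $\nabla u_0(0)$. Put $B=\mathbf n^T\nabla^2\bar u$. If $c_0$ is small, then $B$ takes values in $\mathcal U$. In the variable $x/h$, the maps $B$ and $h^{-2}\bar D$ satisfy the hypotheses of Proposition~\ref{prop:model}. With the resulting $v$ and $\psi$, define $u'=u+w$, where
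\[
 w(x)=h^2\,\mathbf n(x)\,v(x/h)+\tfrac12h^3\,\nabla\bar u\,(\bar u^*e)^{-1}\psi(x/h).
\]

We have $\nabla\bar u^Tw=\frac12h^3\psi(x/h)$. Using Proposition~\ref{prop:model}(ii), and evaluating $v$, $\psi$ and their derivatives at $x/h$, we obtain
\begin{align*}
 2\sym(\nabla\bar u^T\nabla w)&=2\sym\nabla(\nabla\bar u^Tw)-2\langle\nabla^2\bar u,w\rangle
 =h^2(\sym\nabla\psi-2Bv)+O_\infty(h^3,h\delta),\\
 \nabla w&=h\,\mathbf n\nabla v+O_\infty(h^2,h\delta).
\end{align*}
Now
\[
 g-u'^*e=(D-\bar D)+\bigl[\bar D-2\sym(\nabla\bar u^T\nabla w)-\nabla w^T\nabla w\bigr]-2\sym\bigl(\nabla(u-\bar u)^T\nabla w\bigr).
\]
By Proposition~\ref{prop:model}(i), \eqref{eq:moll} and $h\leq K^{-602}$, each of the three terms is $O_J(h^2K^{-594},h\delta)$. Since $\lambda'=K^{-176}h\leq h\delta$, it follows that
\begin{equation}\label{eq:new1}
 g-u'^*e=O_J(K^{-242}\lambda'^2,\lambda').
\end{equation}
Differentiating $w$ further, we find
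\[
 \nabla^2w=\mathbf n\nabla^2v+O_\infty(h/\delta,h\delta),\qquad
 \nabla^3w=h^{-1}\mathbf n\nabla^3v+O_\infty(\delta^{-2},h\delta).
\]
As $h/\delta\leq K^{-49}$ and $\delta^{-2}\leq h^{-1}$, Proposition~\ref{prop:model}(iii) gives (ii), and also
\begin{equation}\label{eq:new2}
 \nabla^3u'=O_{J-1}(K^{17}/h,h\delta)=O_{J-1}(K^{-159}/\lambda',\lambda').
\end{equation}
Finally, $K'^{-240}=K^{-241.2}$ and $K'^{-156}=K^{-156.78}$, so for large $K$ the constants in \eqref{eq:new1} and \eqref{eq:new2} are absorbed. Together with $\lambda'\leq K^{-778}\leq K'^{-600}$, this proves (i).
\end{proof}

\section{Remarks on the dimension and the regularity}\label{sc:remarks}

\subsection{The dimension}
The assumption that $n$ is large enters only through Proposition~\ref{prop:geometry}. The resulting $n_0(r)$ is very large, and the proof says nothing about small dimensions. Let $N_2(n)$ be the least $N$ such that every smooth metric in dimension $n$ has local $C^2$ isometric embeddings into $\R^N$. Theorem~\ref{thm:main} shows that
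\[
 s_n-N_2(n)\to\infty\qquad\text{as }n\to\infty,
\]
but it does not determine $N_2(n)$. The products $\xi\odot\zeta$ form a projective variety of dimension $2n-2$, and a generic $W$ has codimension $n+r$ in $S$. So for $r>n-2$ a generic second fundamental form has no characteristic direction, and a different construction would be needed to reach such dimensions.

\subsection{The regularity}
The proof uses only finitely many derivatives of $g$. The exponent $\alpha=10^{-3}$ is independent of $n$ and $r$, and we have not tried to optimize it. The result is local because the second fundamental form must stay near $B_0$ throughout the iteration.

\begin{thebibliography}{CHIL26}

\bibitem[BBG83]{BBG} E.~Berger, R.~Bryant, and P.~Griffiths, \emph{The Gauss equations and rigidity of isometric embeddings}, Duke Math. J. \textbf{50} (1983), 803--892.

\bibitem[BGY83]{BGY} R.~Bryant, P.~Griffiths, and D.~Yang, \emph{Characteristics and existence of isometric embeddings}, Duke Math. J. \textbf{50} (1983), 893--994.

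\bibitem[CHI25]{CHI} W.~Cao, J.~Hirsch, and D.~Inauen, \emph{A Nash--Kuiper theorem for isometric immersions beyond Borisov's exponent}, arXiv:2503.13867.

\bibitem[CHIL26]{CHIL} W.~Cao, J.~Hirsch, D.~Inauen, and M.~Lewicka, \emph{Full flexibility of the Monge--Amp\`ere system in codimension $d_*-d+1$}, arXiv:2603.28909.

\bibitem[Car27]{Car} \'E.~Cartan, \emph{Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien}, Ann. Soc. Polon. Math. \textbf{6} (1927), 1--7.

\bibitem[CDS12]{CDS} S.~Conti, C.~De~Lellis, and L.~Sz\'ekelyhidi, Jr., \emph{$h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings}, Nonlinear Partial Differential Equations, Abel Symp., vol.~7, Springer, 2012, pp.~83--116.

\bibitem[DS17]{DS} S.~Daneri and L.~Sz\'ekelyhidi, Jr., \emph{Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. \textbf{224} (2017), 471--514.

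\bibitem[ERS66]{ERS} P.~Erd\H{o}s, A.~R\'enyi, and V.~T.~S\'os, \emph{On a problem of graph theory}, Studia Sci. Math. Hungar. \textbf{1} (1966), 215--235.

\bibitem[Gro86]{PDR} M.~Gromov, \emph{Partial Differential Relations}, Springer, 1986.

\bibitem[Gro17]{Gro17} M.~Gromov, \emph{Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems}, Bull. Amer. Math. Soc. \textbf{54} (2017), 173--245.

\bibitem[GR70]{GR} M.~Gromov and V.~Rokhlin, \emph{Embeddings and immersions in Riemannian geometry}, Russian Math. Surveys \textbf{25} (1970), no.~5, 1--57.

\bibitem[Jan26]{Jan} M.~Janet, \emph{Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien}, Ann. Soc. Polon. Math. \textbf{5} (1926), 38--43.

\bibitem[K\"al78]{Kal} A.~K\"all\'en, \emph{Isometric embedding of a smooth compact manifold with a metric of low regularity}, Ark. Mat. \textbf{16} (1978), 29--50.

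\bibitem[Kui55]{Kui} N.~Kuiper, \emph{On $C^1$-isometric imbeddings I, II}, Indag. Math. \textbf{17} (1955), 545--556, 683--689.

\bibitem[LL26]{LL} M.~Lewicka and H.~Li, \emph{Flexibility of the isometric immersion system in arbitrary dimension and codimension and the energy scaling of prestrained thin films}, arXiv:2607.15838.

\bibitem[Lon26]{Long} Z.~Long, \emph{Smooth local isometric embeddings in dimension four}, arXiv:2611.10598.

\bibitem[Nas54]{Nash} J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954), 383--396.

\end{thebibliography}

\end{document}
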